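\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{Rigidity of the $C^*$-crossed product of an ergodic action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take two free ergodic probability measure preserving actions of countably infinite groups, and suppose that one of the groups is amenable or one of the actions has spectral gap. We prove that the $C^*$-algebras $L^\infty(X)\rtimes_r\Gamma$ and $L^\infty(Y)\rtimes_r\Lambda$ are isomorphic if and only if the actions are boundedly orbit equivalent. In particular, the $C^*$-algebra $L^\infty(X)\rtimes\Z$ determines an ergodic transformation up to conjugacy and time reversal. The proof combines Popa's conjugacy criterion for Cartan subalgebras with the rounding of fractional matchings to measurable perfect matchings.
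\end{abstract}

\bigskip

Let a countably infinite group $\Gamma$ act on a standard probability space $(X,\mu)$. All actions in this note are free, ergodic and measure preserving. The finite sums $\sum_g a_gu_g$, where $a_g\in L^\infty(X)$ and the unitaries $u_g$ implement the action, form an algebra of operators on $L^2(X)\otimes\ell^2(\Gamma)$. Its weak closure is the group measure space factor of Murray and von Neumann. We are concerned with its \emph{norm} closure, the reduced $C^*$-crossed product $L^\infty(X)\rtimes_r\Gamma$. The problem is to decide how much of the action can be recovered from this $C^*$-algebra alone, when the position of $L^\infty(X)$ in it is not given.

Actions $\Gamma\curvearrowright(X,\mu)$ and $\Lambda\curvearrowright(Y,\nu)$ are \emph{boundedly orbit equivalent} if there is a measure space isomorphism $\theta:X\to Y$ with the following property: for every $g\in\Gamma$ and $h\in\Lambda$ there are finite sets $K\subset\Lambda$ and $L\subset\Gamma$ such that
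\begin{equation}\label{boe}
\theta(gx)\in K\theta(x)\qquad\text{and}\qquad \theta^{-1}(hy)\in L\theta^{-1}(y)
\end{equation}
for almost all $x$ and $y$. Such a $\theta$ induces an isomorphism of the two factors that identifies the two algebras of finite sums, and hence their norm closures. So one cannot hope to recover more than the bounded orbit equivalence class. We show that this much can be recovered.

\begin{theorem}\label{main}
Let $\Gamma\curvearrowright X$ and $\Lambda\curvearrowright Y$ be actions as above. Suppose that $\Lambda$ is amenable, or that $\Lambda\curvearrowright Y$ has spectral gap. Then
\[
L^\infty(X)\rtimes_r\Gamma\;\cong\;L^\infty(Y)\rtimes_r\Lambda
\]
if and only if the two actions are boundedly orbit equivalent. Moreover, for every isomorphism $\Phi$ between these $C^*$-algebras there is a unitary $w\in L^\infty(Y)\rtimes_r\Lambda$ with $w^*\Phi(L^\infty(X))w=L^\infty(Y)$.
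\end{theorem}

Spectral gap means that $L^2(Y)\ominus\mathbb{C}$ has no almost invariant vectors. The hypothesis therefore covers all actions of amenable groups, all actions of Kazhdan groups, and the Bernoulli shifts of all groups. By Belinskaya's theorem \cite{Be}, it follows that ergodic transformations $S$ and $T$ have isomorphic $C^*$-crossed products exactly when $S$ is conjugate to $T$ or to $T^{-1}$. By Austin's theorem \cite{Au}, it follows that the entropy of an action of a finitely generated amenable group is an invariant of the $C^*$-algebra.

The closely related constructions forget much more. All actions of amenable groups give the same von Neumann algebra \cite{C}. For a minimal homeomorphism of the Cantor set, $C(X)\rtimes\Z$ remembers only the strong orbit equivalence class \cite{GPS}, which does not determine the entropy \cite{BH}. The classical positive results keep some additional structure. Arveson \cite{Ar} recovered an ergodic transformation from the norm closed \emph{non-self-adjoint} algebra generated by $L^\infty(X)$ and the implementing unitary. One can also recover the orbit structure from a crossed product together with its distinguished abelian subalgebra; see \cite{FM} for the measurable and \cite{Li} for the topological version. As far as we know, the question for the bare $C^*$-algebra $L^\infty(X)\rtimes_r\Gamma$ had not been answered even for Bernoulli shifts of $\Z$.

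The closest earlier work is on the case where $X$ is replaced by the discrete set $\Gamma$. Then the crossed product is the uniform Roe algebra, and the question is the rigidity problem for these algebras. They determine the space up to coarse equivalence, as was shown by \v{S}pakula and Willett \cite{SW} under property A, and by Baudier, Braga, Farah, Khukhro, Vignati and Willett \cite{BBFKVW} in general. Under property A, White and Willett \cite{WW} obtained bijections, using Hall's theorem, and the uniqueness of the diagonal subalgebra. We follow the outline of this theory. In particular, the Baire category argument for \eqref{uniform} below is adapted from Braga and Farah \cite{BF}, and \eqref{heavy} is the analogue of the main estimate of \cite{BBFKVW}. Two difficulties are specific to our setting. The algebra contains no compact operators, so an isomorphism is not evidently spatial. And the bijection has to be measurable, which Hall's condition does not guarantee \cite{La}.

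\begin{definition}
Let $R$ be the orbit relation of $\Lambda\curvearrowright Y$. As in \cite{FM}, we view an element $a$ of the group measure space factor $M$ as a measurable \emph{matrix} $a(y,x)$, $(y,x)\in R$, which defines a bounded operator on $\ell^2$ of almost every orbit. The norm of $a$ is the essential supremum of the norms of these operators, and $\dist$ always refers to this norm. The diagonal matrices form $L^\infty(Y)$, the conditional expectation $E$ takes a matrix to its diagonal, and $\tau(a)=\int E(a)\,d\nu$ is the trace. The unitary $v_h$ of $h\in\Lambda$ is the permutation matrix with $v_h(hy,y)=1$. For a finite $K\subset\Lambda$, let
\[
B_K=\sum_{h\in K}L^\infty(Y)v_h=\{a\in M:\ a(y,x)=0\text{ unless }y\in Kx\}.
\]
A measurable subset of $R$, viewed as the edge set of a graph between two copies of $Y$, is a \emph{bipartite graphing}. We write $N(S)$ for the set of neighbors of a vertex set $S$.
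\end{definition}

We quote three results. Null sets will be discarded without comment.

\begin{theorem}\label{popa}[Popa, \cite[Theorem A.1]{P1} and \cite[Section 2]{P2}]
Let $P$ be a Cartan subalgebra of $M$. Suppose that there are a finite $K\subset\Lambda$ and $c>0$ such that $\sum_{h\in K}\|E(av_h^*)\|_2^2\geq c$ for every unitary $a\in P$. Then $uPu^*=L^\infty(Y)$ for some unitary $u\in M$.
\end{theorem}

\begin{theorem}\label{bks}[Bowen--Kun--Sabok, \cite[Lemma 2.3 and Theorem 1.1]{BKS}]
Let $G$ be a hyperfinite, locally finite bipartite graphing.

(a) If $G$ has a perfect matching, not necessarily measurable, then it has a measurable fractional perfect matching, that is, a measurable nonnegative function on the edges with sum $1$ at every vertex.

(b) If $G$ is one-ended and has a measurable fractional perfect matching that is positive on all edges, then it has a measurable perfect matching.
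\end{theorem}

\begin{theorem}\label{ln}[Lyons--Nazarov, \cite{LN}; see also \cite{GMP}]
Let $G$ be a bipartite graphing of bounded degree whose two sides have measure $1$. Suppose that $\nu(N(S))\geq\min\{2\nu(S),2/3\}$ for every measurable subset $S$ of either side. Then $G$ has a measurable perfect matching.
\end{theorem}

Theorem \ref{popa} will give an orbit equivalence, but with no bound on its cocycle. We will correct it by a measurable perfect matching in a graph chosen so that every perfect matching has the required displacement. Theorem \ref{bks} was used in this way by Tim\'ar \cite{T}, for matchings of Poisson processes.

\begin{proof}[\bf Proof of Theorem \ref{main}]
One implication was noted above. For the other, let $\Phi$ be an isomorphism from $L^\infty(X)\rtimes_r\Gamma$ onto $C:=L^\infty(Y)\rtimes_r\Lambda\subset M$.

\step{The isomorphism preserves the trace.}
The tracial state $\sigma=\tau\circ\Phi$ is faithful. It is also extreme among the tracial states, because its GNS representation generates the factor $M$. For $g\neq e$, freeness lets us partition $X$ into three measurable sets $S$, each with $gS\cap S=\emptyset$. Hence, for $a\in L^\infty(X)$,
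\[
\sigma(au_g)=\sum_S\sigma(1_S\,au_g1_S)=0.
\]
So $\sigma=m\circ E_X$, where $E_X$ is the canonical expectation onto $L^\infty(X)$ and $m$ is a $\Gamma$-invariant state on $L^\infty(X)$.

Write $m=m_n+m_s$ as the sum of its normal and singular parts. This decomposition is unique, so both parts are invariant, and $m_n=s\mu$ for some $s\geq0$ by ergodicity. A singular positive functional vanishes on some nonzero projection, so faithfulness gives $s>0$. Now $\sigma$ is the sum of the positive traces $s\mu\circ E_X$ and $m_s\circ E_X$, and extremality forces $\sigma=\mu\circ E_X$.

It follows that $\Phi$ extends to a trace preserving isomorphism of the two factors, and we identify them. Thus $M$ has two Cartan subalgebras, $P=L^\infty(X)$ and $Q=L^\infty(Y)$, both contained in $C$. Put $A_L=\sum_{g\in L}Pu_g$ for finite $L\subset\Gamma$. Each of $\bigcup_LA_L$ and $\bigcup_KB_K$ is norm dense in $C$, and the subspaces $A_L$ and $B_K$ are ultraweakly closed. We will use that for any ultraweakly closed subspace $W\subset M$,
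\begin{equation}\label{closed}
\{a\in M:\dist(a,W)\leq\varepsilon\}\quad\text{is convex and ultraweakly closed.}
\end{equation}
Indeed, closed balls of $M$ are ultraweakly compact. So the distance to $W$ is attained, and the set in \eqref{closed} is the sum of $W$ and a compact ball.

\step{The approximation is uniform.}
We claim that for every $\varepsilon>0$ there are finite $K\subset\Lambda$ and $L\subset\Gamma$ such that
\begin{equation}\label{uniform}
\dist(a,B_K)\leq\varepsilon\|a\|\ \text{ for all }a\in P,
\qquad
\dist(b,A_L)\leq\varepsilon\|b\|\ \text{ for all }b\in Q.
\end{equation}
The two statements are symmetric, and we prove the first.

The projections of $P$ form a complete metric space with the distance $\tau(|p-p'|)$. It is covered by the countably many sets $\{p:\dist(p,B_K)\leq\varepsilon\}$, which are closed by \eqref{closed}. By Baire's theorem one of these sets, belonging to $K$ say, contains a ball of radius $\eta>0$ around some $p_0$. If $\tau(p)<\eta$, then $p=(p_0\vee p)-p_0(1-p)$ is the difference of two elements of this ball, so $\dist(p,B_K)\leq2\varepsilon$.

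Since $\mu$ has no atoms, we can fix projections $e_1,\dots,e_n\in P$ with sum $1$ and $\tau(e_i)<\eta$. Given an arbitrary projection $p\in P$, choose $b_i\in B_K$ with $\|pe_i-b_i\|\leq2\varepsilon$. The $e_i$ are orthogonal, so
\[
\Bigl\|p-\sum_ie_ib_ie_i\Bigr\|=\max_i\|e_i(pe_i-b_i)e_i\|\leq2\varepsilon .
\]
We have $\|b_i\|\leq1+2\varepsilon$, and the finitely many $e_i$ lie in $C$. So there is a finite $K'$, independent of $p$, such that replacing the $e_i$ by close enough elements of $B_{K'}$ changes $\sum_ie_ib_ie_i$ by at most $\varepsilon$. Hence $\dist(p,B_{K'KK'})\leq3\varepsilon$ for all projections $p\in P$. Positive contractions in $P$ are norm limits of convex combinations of projections, and every contraction in $P$ has the form $a_1-a_2+ia_3-ia_4$ with positive contractions $a_j$. This proves \eqref{uniform} with $12\varepsilon$ in place of $\varepsilon$, which suffices.

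\step{Conjugating inside $M$.}
Apply \eqref{uniform} with $\varepsilon=1/2$. For a unitary $a\in P$, the sum $\sum_{h\in K}\|E(av_h^*)\|_2^2$ is the squared length of the projection of $a$ onto the $L^2$-closure of $B_K$, so it is at least $3/4$. Theorem \ref{popa} provides a unitary $u\in M$ with $uPu^*=Q$. This $u$ need not belong to $C$.

Conjugation by $u$ induces a measure space isomorphism between $X$ and $Y$. We use it to identify the two spaces, and keep both letters only to name the two sides of a bipartite graph. The unitary $uu_gu^*$ normalizes $Q$ and induces the transformation $g$. So $(gx,x)\in R$, and the matrix of $uu_gu^*$ has entries of modulus $1$ at the pairs $(gx,x)$ and vanishes elsewhere. In particular,
\begin{equation}\label{AL}
\text{every }a\in uA_Lu^*\text{ satisfies }a(x',x)=0\text{ unless }x'\in Lx.
\end{equation}

\step{Every row of $u$ has a large entry.}
The weights $|u(x,y)|^2$ form a fractional perfect matching between $X$ and $Y$. We show that for some $\delta>0$ there is a measurable $f:X\to Y$ with
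\begin{equation}\label{heavy}
|u(x,f(x))|\geq\delta\qquad\text{for all }x.
\end{equation}
Take $L$ from \eqref{uniform} with $\varepsilon=1/2$. If $q\in Q$ is unitary, then column $x$ of $uqu^*$ is a unit vector, and by \eqref{AL} its part outside $Lx$ has length at most $1/2$. So $\sum_{g\in L}|(uqu^*)(gx,x)|^2\geq3/4$.

Let $S_1,\dots,S_n$ be a measurable partition of $Y$, and put $p_i=u1_{S_i}u^*$. Apply the last inequality to $q=\sum_i\pm1_{S_i}$ and average over the signs. Since the $p_i$ are positive and add up to $1$,
\[
\frac34\leq\sum_{g\in L}\sum_i|p_i(gx,x)|^2
\leq\sum_{g\in L}\sum_ip_i(gx,gx)\,p_i(x,x)
\leq|L|\max_i\sum_{y\in S_i}|u(x,y)|^2 .
\]
Along a refining sequence of partitions that separates points, the last maximum tends to $\max_y|u(x,y)|^2$. This gives \eqref{heavy} with $\delta^2=3/(4|L|)$. The columns of $u$ are unit vectors, so every point has at most $\delta^{-2}$ preimages under $f$.

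\step{In norm, $u^*$ is concentrated near the graph of $f$.}
For finite $K\subset\Lambda$ consider the ultraweakly closed subspace
\[
W_K=\{a\in M:\ a(y,x)=0\text{ unless }y\in Kf(x)\}.
\]
We claim that
\begin{equation}\label{band}
\inf_K\dist(u^*,W_K)=0.
\end{equation}
Define $F(y,x)=1/u(x,y)$ if $y=f(x)$, and $F(y,x)=0$ otherwise. This matrix has one nonzero entry in each column and at most $\delta^{-2}$ in each row, all of modulus at most $\delta^{-1}$. So $F\in M$ and $\|F\|\leq\delta^{-2}$. By construction, $E(uF)=1$.

Since $Q$ is maximal abelian, $E(a)$ lies in the ultraweakly closed convex hull of $\{qaq^*:q\in Q\text{ unitary}\}$ for every $a\in M$. Take $a=uF$ and multiply by $u^*$ on the left. We see that $u^*$ lies in the ultraweakly closed convex hull of the elements
\[
(u^*qu)\,Fq^*,\qquad q\in Q\text{ unitary}.
\]
Here $u^*qu$ is a unitary of $P$, and $B_KFq^*\subset W_K$. So if $K$ corresponds to $\varepsilon$ in \eqref{uniform}, then all these elements are within $\varepsilon\delta^{-2}$ of $W_K$. By \eqref{closed} the same holds for $u^*$, which proves \eqref{band}.

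\step{The matching.}
Our next aim is a measurable bijection $\theta:X\to Y$ and a finite $K_0\subset\Lambda$ such that
\begin{equation}\label{match}
\theta(x)\in K_0f(x)\qquad\text{for all }x.
\end{equation}
This is the only place where the hypothesis on $\Lambda\curvearrowright Y$ is needed.

By \eqref{band}, we can fix a finite symmetric $K\ni e$ and $V\in W_K$ with $\|u^*-V\|<1$. Then $V$ is invertible in $M$. Let $G_K$ be the bipartite graphing in which $x\in X$ is joined to the points of $Kf(x)\subset Y$. Its degrees are at most $|K|\delta^{-2}$.

Suppose first that the action has spectral gap. For measurable $S\subset X$, the operator $V1_S$ has right support $1_S$, and its left support is at most $1_{N(S)}$. The two supports have equal trace, so $\nu(N(S))\geq\nu(S)$. Using $V^*$, we get the same for subsets of $Y$. By the spectral gap, some symmetric probability measure with finite support $D\subset\Lambda$ has an averaging operator $T$ of norm at most $1/10$ on $L^2(Y)\ominus\mathbb{C}$. For $S\subset Y$,
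\[
\nu(S)=\langle T1_S,1_{DS}\rangle\leq\nu(S)\nu(DS)+\tfrac1{10}\sqrt{\nu(S)\nu(DS)},
\]
and so $\nu(DS)\geq\min\{2\nu(S),2/3\}$. In $G_{DK}$, the neighborhood of $S\subset X$ is $D\,N(S)$ and that of $S\subset Y$ is $N(DS)$, where $N$ still refers to $G_K$. Hence Theorem \ref{ln} applies to $G_{DK}$ and gives \eqref{match}.

Now suppose that $\Lambda$ is amenable, so that $R$ is hyperfinite \cite{OW}. Within an orbit, the columns of $V$ indexed by a finite $S\subset X$ are linearly independent and supported on $N(S)$. So $|N(S)|\geq|S|$, and the rows give the same for finite $S\subset Y$. By Hall's theorem for locally finite graphs, $G_K$ has a perfect matching. By Theorem \ref{bks}(a) it has a measurable fractional perfect matching $\varphi$, which we extend by zero to all other pairs. Then
\[
\varphi'(x,y)=\frac1{|K|}\sum_{h\in K}\varphi(x,hy)
\]
is a measurable fractional perfect matching of $G_{K^2}$. Let $G$ consist of the edges where $\varphi'$ is positive, and let $\Lambda_0$ be the subgroup generated by $K$.

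For every $y$ there is an $x$ with $\varphi(x,y)>0$, and this $x$ is adjacent in $G$ to all of $Ky$. Conversely, every $x$ has a neighbor in $G$, and any two of its neighbors differ by an element of $K^4$. So the components of $G$ are the sets $f^{-1}(O)\sqcup O$, where $O$ is a $\Lambda_0$-orbit, and each of them is quasi-isometric to $\Lambda_0$. A finitely generated amenable group is finite, one-ended or two-ended. If $\Lambda_0$ is finite, then the components are finite bipartite graphs with a fractional perfect matching, and we choose a perfect matching in each of them measurably. If $\Lambda_0$ is one-ended, we apply Theorem \ref{bks}(b) to $G$ and $\varphi'$. In both cases \eqref{match} holds with $K_0=K^2$.

\step{The two-ended case.}
Here a fractional matching is not enough \cite{La}, and we use the invertibility of $V$ once more. It yields an integer flow across each cut, a form of Kitaev's index of a band matrix \cite[Appendix C]{K}.

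Being two-ended, $\Lambda_0$ has a finite normal subgroup $\Delta$ whose quotient is infinite cyclic or infinite dihedral. Either quotient has a Cayley graph that is a bi-infinite path. So the $\Delta$-orbits within a $\Lambda_0$-orbit $O$, which we call \emph{blocks}, are arranged measurably along a bi-infinite path, possibly with no preferred direction. Elements of $K$ move a block by at most some constant number $r$ of steps. For the moment, number the blocks of $O$ consecutively as $Y_i$, $i\in\Z$. Put $X_i=f^{-1}(Y_i)$ and $d=|\Delta|=|Y_i|$.

The matrix $V$ is a direct sum over the $\Lambda_0$-orbits, so it restricts to an invertible operator $V_O:\ell^2(f^{-1}(O))\to\ell^2(O)$. Let $V_{\leq i}$ be its submatrix with columns $\bigcup_{j\leq i}X_j$ and rows $\bigcup_{j\leq i}Y_j$, and define $V_{>i}$ similarly. The operator $V_{\leq i}\oplus V_{>i}$ differs from $V_O$ in at most $2rd$ rows. So it is Fredholm of index $0$, and its kernel and cokernel have dimension at most $2rd$. The integers $k_i=\operatorname{ind}V_{\leq i}$ therefore satisfy
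\[
|k_i|\leq2rd,\qquad \operatorname{ind}V_{>i}=-k_i,\qquad k_i-k_{i-1}=|X_i|-d.
\]
The last identity holds because adding a column raises the index by one and adding a row lowers it by one.

Consider the two partitions of the real line into the intervals
\[
I_i=\bigl(d(i-1)+k_{i-1},\,di+k_i\bigr]\qquad\text{and}\qquad J_j=\bigl(d(j-1),\,dj\bigr],
\]
of lengths $|X_i|$ and $|Y_j|$ respectively. Let $n_{ij}$ be the length of $I_i\cap J_j$. These are nonnegative integers with $\sum_jn_{ij}=|X_i|$ and $\sum_in_{ij}=|Y_j|$, and they vanish when $|i-j|>2r+1$.

Shifting the numbering translates all the intervals. Reversing it, by $Y'_i=Y_{1-i}$, gives $k'_i=-k_{-i}$, and so reflects all the intervals in the origin, up to endpoints. Hence $n_{ij}$ depends only on the ordered pair of blocks, and not on the numbering. It does so measurably, since the dimension of the kernel of a measurable family of operators is measurable. Using a fixed Borel linear order of $Y$, split each $X_i$ into parts of sizes $(n_{ij})_j$ and each $Y_j$ into parts of sizes $(n_{ij})_i$, and match the corresponding parts in increasing order. Only finitely many elements of $\Lambda_0$ move a block by at most $2r+1$ steps, so \eqref{match} holds in this case too.

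\step{Conclusion.}
The bijection $\theta$ in \eqref{match} has its graph in $R$, so it preserves the measure. Let $\pi\in M$ be the permutation matrix with $\pi(\theta(x),x)=1$, and set $w=u^*\pi^*$. By \eqref{match}, $W_K\pi^*\subset B_{KK_0^{-1}}$ for every finite $K$. So \eqref{band} shows that $w\in C$. Moreover $w^*Pw=\pi Q\pi^*=Q$, which is the last assertion of the theorem.

Let $g\in\Gamma$. The matrix $w^*u_gw=\pi(uu_gu^*)\pi^*$ has entries of modulus $1$ at the pairs $(\theta(gx),\theta(x))$. It belongs to $C$, so its distance from some $B_K$ is less than $1$. This forces $\theta(gx)\in K\theta(x)$ for almost every $x$.

Let $h\in\Lambda$. Then $wv_hw^*\in C$ has distance less than $1$ from some $A_L$. Conjugating by $u$, we find that $\pi^*v_h\pi$ has distance less than $1$ from $uA_Lu^*$. This matrix has entries $1$ at the pairs $(\theta^{-1}(hy),\theta^{-1}(y))$, so \eqref{AL} gives $\theta^{-1}(hy)\in L\theta^{-1}(y)$ for almost every $y$. We have verified \eqref{boe}.
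\end{proof}

\begin{remark}
We do not know whether Theorem \ref{main} holds when the groups are nonamenable and neither action has spectral gap. The proof up to and including \eqref{band} works for arbitrary actions. In particular, the two Cartan subalgebras are always conjugate in $M$, so isomorphism of the $C^*$-crossed products always implies orbit equivalence. The full conclusion holds whenever one of the graphings $G_K$ has a measurable perfect matching.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{Ar} W. Arveson, Operator algebras and measure preserving automorphisms, \emph{Acta Math.} 118 (1967).

\bibitem{Au} T. Austin, Behaviour of entropy under bounded and integrable orbit equivalence, \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem{BBFKVW} F. Baudier, B. Braga, I. Farah, A. Khukhro, A. Vignati and R. Willett, Uniform Roe algebras of uniformly locally finite metric spaces are rigid, \emph{Invent. Math.} 230 (2022).

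\bibitem{Be} R. Belinskaya, Partitions of Lebesgue space in trajectories defined by ergodic automorphisms, \emph{Funct. Anal. Appl.} 2 (1968).

\bibitem{BKS} M. Bowen, G. Kun and M. Sabok, Perfect matchings in hyperfinite graphings, arXiv:2106.01988.

\bibitem{BH} M. Boyle and D. Handelman, Entropy versus orbit equivalence for minimal homeomorphisms, \emph{Pacific J. Math.} 164 (1994).

\bibitem{BF} B. Braga and I. Farah, On the rigidity of uniform Roe algebras over uniformly locally finite coarse spaces, \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{C} A. Connes, Classification of injective factors, \emph{Ann. of Math.} 104 (1976).

\bibitem{FM} J. Feldman and C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras II, \emph{Trans. Amer. Math. Soc.} 234 (1977).

\bibitem{GPS} T. Giordano, I. Putnam and C. Skau, Topological orbit equivalence and $C^*$-crossed products, \emph{J. Reine Angew. Math.} 469 (1995).

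\bibitem{GMP} \L. Grabowski, A. M\'ath\'e and O. Pikhurko, Measurable equidecompositions for group actions with an expansion property, \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem{K} A. Kitaev, Anyons in an exactly solved model and beyond, \emph{Ann. Physics} 321 (2006).

\bibitem{La} M. Laczkovich, Closed sets without measurable matching, \emph{Proc. Amer. Math. Soc.} 103 (1988).

\bibitem{Li} X. Li, Continuous orbit equivalence rigidity, \emph{Ergodic Theory Dynam. Systems} 38 (2018).

\bibitem{LN} R. Lyons and F. Nazarov, Perfect matchings as IID factors on non-amenable groups, \emph{European J. Combin.} 32 (2011).

\bibitem{OW} D. Ornstein and B. Weiss, Ergodic theory of amenable group actions I: The Rohlin lemma, \emph{Bull. Amer. Math. Soc.} 2 (1980).

\bibitem{P1} S. Popa, On a class of type II$_1$ factors with Betti numbers invariants, \emph{Ann. of Math.} 163 (2006).

\bibitem{P2} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups I, \emph{Invent. Math.} 165 (2006).

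\bibitem{SW} J. \v{S}pakula and R. Willett, On rigidity of Roe algebras, \emph{Adv. Math.} 249 (2013).

\bibitem{T} \'A. Tim\'ar, A factor matching of optimal tail between Poisson processes, \emph{Combinatorica} 43 (2023).

\bibitem{WW} S. White and R. Willett, Cartan subalgebras in uniform Roe algebras, \emph{Groups Geom. Dyn.} 14 (2020).

\end{thebibliography}

\end{document}
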